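\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\s}{{\mathfrak s}}
\newcommand{\uu}{{\mathfrak u}}
\newcommand{\z}{{\mathfrak z}}
\newcommand{\LL}{{\mathfrak L}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\codim}{codim}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
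\numberwithin{equation}{section}

\begin{document}

\title[Abstract homomorphisms into diffeomorphism groups]{On abstract homomorphisms of isotropic algebraic groups into diffeomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simply connected, absolutely almost simple, isotropic algebraic group over an uncountable field $k$, and let $M$ be a closed manifold. We describe all homomorphisms $\rho\colon G(k)^+\to\Diff(M)$, with no assumption on continuity, on the rank of $G$, or on the dimension of $M$. We show that $M$ is partitioned into invariant submanifolds, on each of which $\rho$ is composed of a ring homomorphism from $k$ to a finite-dimensional real algebra $B$ and a smooth action of a covering of the Lie group $G(B)$. This is the analogue of the Borel--Tits theorem for actions on manifolds, and it applies to every noncompact simple Lie group. As a consequence, an action of $SL_n(\R)$ by diffeomorphisms of a closed manifold of dimension less than $2n-2$ is automatically smooth, and this bound is sharp.
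\end{abstract}

\maketitle

\section{Introduction and statement of the main results}\label{S:I}

The group structure of a simple group of Lie type largely determines its topology and its ground field. Van der Waerden \cite{vdW} proved that bounded finite-dimensional representations of compact simple Lie groups are automatically continuous, and Freudenthal \cite{Fr} proved the same for isomorphisms of absolutely simple real Lie groups. Borel and Tits \cite{BT} treated isotropic groups over arbitrary infinite fields. They showed that a homomorphism with Zariski-dense image in a simple algebraic group is composed of a field embedding and an isogeny. For nonreductive targets, derivations of the field give further examples, and Borel and Tits conjectured (\cite{BT}, 8.19) that one obtains all homomorphisms by allowing ring homomorphisms into finite-dimensional commutative algebras in place of field embeddings. Cases of this conjecture are established in \cite{LR}, \cite{R1}, \cite{R2} and \cite{RR}.

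The Zimmer program asks which rigidity properties of linear representations survive when the target is the group $\Diff(M)$ of diffeomorphisms of a closed manifold (see \cite{Fi}). Gonen Cohen \cite{GC} recently asked how far the theorem of Borel and Tits carries over to this setting, and stated a conjecture for the field $\Q$. For a general field, the problem reads as follows.

\vskip2mm

\noindent (P) \ \ \parbox[t]{0.9\textwidth}{Let $G$ be an isotropic simple algebraic group over an infinite field $k$, and let $G(k)^+$ be the subgroup of $G(k)$ generated by the $k$-points of the unipotent radicals of the parabolic $k$-subgroups. {\it Is every abstract homomorphism $G(k)^+\to\Diff(M)$ built from ring homomorphisms of $k$ and smooth actions of Lie groups?}}

\vskip2mm

The earlier results on (P) that we know of assume that the rank is at least two and that $\dim M$ is small compared with the rank. Morris and Zimmer \cite{MZ} showed that volume-preserving actions of $SL_n(\Q)$ in dimension less than $n$ are trivial. By the work of Brown, Fisher and Hurtado \cite{BFH}, all smooth actions of this group in dimension less than $n-1$ are trivial. The actions in dimension $n-1$ are determined in \cite{GC}, \S 6, using a theorem of Brown, Rodriguez Hertz and Wang. The paper \cite{GC} also shows that the analogous statement for actions by homeomorphisms is false. In another direction, Hurtado \cite{Hu} proved that all homomorphisms between identity components of diffeomorphism groups of closed manifolds are continuous. No such statement holds for Lie groups, since $SL_n(\R)$ acts on $\C P^{n-1}$ through each of the discontinuous embeddings $\R\to\C$.

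In this paper we solve (P) for all uncountable fields, in every rank and every dimension. To our knowledge, the result is new even for $SL_2(\R)$.

Let $G$ be a simply connected, absolutely almost simple, isotropic group over $k$, with Lie algebra $\g$. We let $\Gamma$ denote either $G(k)^+$ or, when $k=\R$, the universal covering group of the Lie group $G(\R)$. For $k=\R$ or $\C$ one has $G(k)^+=G(k)$, so every connected noncompact Lie group with simple Lie algebra is a quotient of some $\Gamma$. If $B$ is a finite-dimensional commutative $\R$-algebra and $f\colon k\to B$ is a ring homomorphism, then $G(B)$ is a connected real Lie group, and $f$ induces a homomorphism $F\colon\Gamma\to G(B)$.

Let $\rho\colon\Gamma\to\Diff(M)$ be a homomorphism and $O\subset M$ an invariant immersed submanifold. We say that $\rho$ is {\it standard on $O$} if there are $B$ and $f$ as above, with $f(k)$ spanning $B$, a connected covering group $\widehat G$ of $G(B)$, a homomorphism $\widehat F\colon\Gamma\to\widehat G$ lifting $F$, and a smooth action $\sigma$ of $\widehat G$ on $O$ such that
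$$
\rho(\gamma)\vert_O=\sigma(\widehat F(\gamma))\qquad\text{for all }\gamma\in\Gamma.
$$
We allow $B=0$, which accounts for fixed points.

\begin{main}
Let $k$ be an uncountable field, $M$ a closed manifold, and $\rho\colon\Gamma\to\Diff(M)$ a nontrivial abstract homomorphism. Then $k$ has characteristic zero, and the following hold.
\begin{enumerate}
\item There is a unique homomorphism of Lie rings $d\rho\colon\g\to\Vect(M)$ such that $\rho(\exp N)=\exp(d\rho(N))$ for every nilpotent $N\in\g$.
\item The manifold $M$ is a disjoint union of invariant connected immersed submanifolds $O$, and $\rho$ is standard on each of them. The action $\sigma$ is transitive on $O$, and $\dim B$ is bounded in terms of $\dim G$ and $\dim M$.
\item If $\rho$ has a dense orbit, then $\rho$ is standard on $M$.
\end{enumerate}
If $\Gamma$ is $G(\R)$ or $G(\C)$, one can take $\widehat G=G(B)$ in {\rm (2)} and {\rm (3)}.
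\end{main}

In general no single finite-dimensional algebra serves for all the submanifolds $O$ (Example \ref{E:family}). We mention three consequences. In the first two, $h^\vee$ is the dual Coxeter number of the absolute root system, so that $h^\vee=n$ for $SL_n$.

\begin{cor}\label{C:cont}
Let $L$ be a connected noncompact Lie group whose Lie algebra is absolutely simple. If $\dim M<2h^\vee-2$, then every abstract homomorphism $L\to\Diff(M)$ is a smooth action of $L$. If the Lie algebra is split, then $L$ has a discontinuous action by diffeomorphisms on a closed manifold of dimension $2h^\vee-2$.
\end{cor}

\begin{cor}\label{C:fields}
Let $k$ be uncountable. Then $G(k)^+$ acts nontrivially by diffeomorphisms on some closed manifold if and only if $k$ embeds in $\C$. If $k$ does not embed in $\R$, the manifold has dimension at least $2h^\vee-2$. In particular, the abstract group $SL_n(\Q_p)$ has a nontrivial action in dimension $d$ if and only if $d\geq 2n-2$.
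\end{cor}

\begin{cor}\label{C:Q}
Let $n\geq2$. A homomorphism $SL_n(\Q)\to\Diff(M)$ extends to a smooth action of $SL_n(\R)$ if and only if it extends, as an abstract homomorphism, to $SL_n(k)$ for some uncountable field $k\supset\Q$.
\end{cor}

The conjecture of \cite{GC} predicts that the first condition in Corollary \ref{C:Q} always holds. We do not prove that conjecture.

The main difficulty in the proof is to show that unipotent elements embed in flows. After collecting some estimates in \S\ref{S:E}, we use the image of a root subgroup to define a norm on $k$ in \S\ref{S:B}, and so obtain a real Banach algebra. For linear representations, Kassabov and Sapir \cite{KS} and Rapinchuk \cite{R1} attach a ring to a representation by taking the Zariski closure of the image of a root subgroup, and our algebra is an analytic counterpart of theirs. Its spectral radius controls displacement in the $C^0$ norm, but only for diffeomorphisms that are $C^1$-close to the identity. In \S\ref{S:C} we overcome this loss of a derivative by an iteration and construct the flows. Iterated commutators of diffeomorphisms near the identity were used by Ghys \cite{Gh} and by Eskif and Rebelo \cite{ER}, among others, and the use of interpolation is familiar from Nash--Moser theory. In \S\ref{S:L} we assemble the flows into the homomorphism $d\rho$. In \S\ref{S:F} we show that it has finite-dimensional image along each orbit, which completes the proof of the Main Theorem. The corollaries are proved in \S\ref{S:A}.

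\vskip2mm

\noindent{\bf Notations and conventions.} A closed manifold is a compact $C^\infty$ manifold without boundary. The group $\Diff(M)$ consists of $C^\infty$ diffeomorphisms, and with the $C^\infty$ topology it is a Polish group. We write $\Vect(M)$ for the space of smooth vector fields and $\exp Z$ for the time-one map of $Z\in\Vect(M)$. The bracket is $[Z,Z']=\frac{d}{ds}\big\vert_{s=0}(\exp sZ)_*Z'$, so that the differential of a smooth left action is a homomorphism of Lie algebras. The letter $q$ always denotes a rational number, and limits in $q$ refer to the real absolute value.

\section{Some estimates for diffeomorphisms}\label{S:E}

We fix an embedding $M\subset\R^D$ and measure distances in $\R^D$. Diffeomorphisms and vector fields then become maps $M\to\R^D$. For a smooth map $\varphi\colon M\to\R^D$, let $\|\varphi\|_0$ be its supremum norm and $\Lip\varphi$ its Lipschitz constant. The norm $\|\varphi\|_1=\max(\|\varphi\|_0,\Lip\varphi)$ is equivalent to the $C^1$ norm. For $r\geq2$ we choose norms $\|\varphi\|_r$ defining the $C^r$ topologies and increasing with $r$. For $g\in\Diff(M)$ we put
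$$
|g|_r=\|g-\id\|_r .
$$
We use the standard interpolation and composition inequalities (\cite{Ho}, Appendix A; one passes to $M$ by means of an atlas and a tubular neighborhood):
\begin{align}
\|\varphi\|_s&\leq C_{r}\,\|\varphi\|_0^{1-s/r}\,\|\varphi\|_r^{s/r} &&\text{for } 0\leq s\leq r,\label{E:interp}\\
\|\varphi\circ g\|_r&\leq C_{r,L}\,\big(\|\varphi\|_r+\|\varphi\|_1\|g\|_r\big) &&\text{for } r\geq1,\ \Lip g\leq L.\label{E:comp}
\end{align}
We also use that $\Diff(M)$ is a topological group for the $C^1$ topology. Part (ii) of the next lemma is a classical estimate from the theory of transformation groups (cf. \cite{MoZ}, Chapter V).

\begin{lemma}\label{L:est}
Let $g,g_1,\dots,g_m\in\Diff(M)$ and $r\geq1$.
\begin{enumerate}
\item[(i)] $|g^{-1}|_0=|g|_0$, \ $|g_1g_2|_0\leq|g_1|_0+|g_2|_0$, \ and $|g_1gg_1^{-1}|_0\leq(\Lip g_1)\,|g|_0$.
\item[(ii)] $\big|\,|g^m|_0-m|g|_0\,\big|\leq m^2|g|_1|g|_0$.
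\item[(iii)] If $\Lip g_i\leq L$ for all $i$, then $|g_1\cdots g_m|_r\leq C_{r,L,m}\,(1+\sum|g_i|_r)$.
\item[(iv)] If $\sum|g_i|_1\leq1/2$, then $\Lip(g_1\cdots g_m)\leq2$ and
$$
|g_1\cdots g_m|_r\leq\exp\Big(C_r\sum|g_i|_r\Big)-1,
$$
where $C_r$ does not depend on $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is immediate. For (ii), write $g^m-\id=\sum_{i<m}(g-\id)\circ g^i$. Each term differs from $g-\id$ by at most $|g|_1|g^i|_0\leq m|g|_1|g|_0$. For (iii), apply \eqref{E:comp} $m-1$ times, noting that $\|g_i\|_1\leq\max(L,\|\id\|_0)$.

In (iv), every partial product has Lipschitz constant at most $\prod(1+|g_i|_1)<2$. Put $g'=g_2\cdots g_m$. Then $g_1g'-\id=(g_1-\id)\circ g'+(g'-\id)$, so \eqref{E:comp} gives
$$
1+|g_1g'|_r\leq(1+C_r|g_1|_r)(1+|g'|_r),
$$
and we conclude by induction.
\end{proof}

This already settles the case of positive characteristic.

\begin{cor}\label{C:charp}
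If $k$ is uncountable and of positive characteristic, then every homomorphism $\rho\colon G(k)^+\to\Diff(M)$ is trivial.
\end{cor}

\begin{proof}
Let $U$ be the unipotent radical of a proper parabolic $k$-subgroup. The group $U(k)$ is uncountable and has finite exponent $m$. By Lemma \ref{L:est}(ii), every $g\neq\id$ in $\rho(U(k))$ satisfies $|g|_1\geq1/m$. So $\rho(U(k))$ is discrete, hence countable, and $\ker\rho$ contains a nontrivial unipotent element. By Tits's theorem \cite{Ti}, every proper normal subgroup of $G(k)^+$ is central. Thus $\rho$ is trivial.
\end{proof}

From now on, $k$ is an uncountable field of characteristic zero.

\section{A Banach algebra associated to an action}\label{S:B}

In this section and the next we are given a homomorphism $e\colon(k,+)\to\Diff(M)$ and an element $w\in\Diff(M)$. For $u\in k^\times$ we put
\begin{equation}\label{E:h}
h(u)=e(u)\,w\,e(u^{-1})\,w^{-1}e(u)\,w^{-1},
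\end{equation}
and we assume that
\begin{equation}\label{E:conj}
h(u)\,e(a)\,h(u)^{-1}=e(u^2a)\qquad\text{for all }u\in k^\times,\ a\in k.
\end{equation}
For example, given a homomorphism $SL_2(k)\to\Diff(M)$, we can take for $e(a)$ and $w$ the images of
$\left(\begin{smallmatrix}1&a\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.
Then $h(u)$ is the image of $\mathrm{diag}(u,u^{-1})$. Our goal is the following theorem, whose proof is completed in \S\ref{S:C}.

\begin{thm}\label{T:flow}
For each $a\in k$ there is a unique $E(a)\in\Vect(M)$ such that $e(qa)=\exp(qE(a))$ for all $q\in\Q$.
\end{thm}

Every $c\in k$ can be written as $u^2-v^2$ with $u,v\in k^\times$, and then
\begin{equation}\label{E:mult}
e(ca)=h(u)\,e(a)\,h(u)^{-1}\,h(v)\,e(-a)\,h(v)^{-1}.
\end{equation}
In particular, $\ker e$ is an ideal of $k$. The theorem is obvious if $e$ is trivial, so we assume that $e$ is injective. Put
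$$
p_r(a)=\max\big(|e(a)|_r,\ |e(-a)|_r\big).
$$
For $a\in k$, the notation $a\to0$ will mean that $p_1(a)\to0$. By \eqref{E:mult}, if $a\to0$ then $ca\to0$ for every fixed $c$. The group $e(k)$ is uncountable, so it is not discrete in $\Diff(M)$. Hence
\begin{equation}\label{E:small}
\text{there are nonzero $a\in k$ with $p_2(a)$ arbitrarily small.}
\end{equation}
We may therefore define
$$
\|c\|=\limsup_{a\to0,\ a\neq0}\ \frac{p_0(ca)}{p_0(a)}\qquad(c\in k).
$$

\begin{prop}\label{P:norm}
The function $\|\cdot\|$ is a norm on the $\Q$-vector space $k$, with $\|1\|=1$ and $\|bc\|\leq\|b\|\,\|c\|$. If $g\in\Diff(M)$ satisfies $g\,e(a)\,g^{-1}=e(ca)$ for all $a$, then $\|c\|\leq\Lip g$.
\end{prop}

\begin{proof}
The triangle inequality and the last assertion follow from Lemma \ref{L:est}(i). Together with \eqref{E:mult}, they show that $\|c\|$ is finite. Submultiplicativity holds because $a\to0$ implies $ca\to0$. By Lemma \ref{L:est}(ii), for an integer $m$ we have $p_0(ma)/p_0(a)\to|m|$ as $a\to0$. Hence $\|mc\|=|m|\,\|c\|$ for all $c$, and so $\|qc\|=|q|\,\|c\|$ for all $q\in\Q$. Finally, $1\leq\|c\|\,\|c^{-1}\|$ for $c\neq0$.
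\end{proof}

The completion $\mathcal A$ of $k$ is thus a commutative real Banach algebra. By Gelfand theory, the spectral radius of $c\in k$ is
\begin{equation}\label{E:sp}
\lambda(c):=\lim_{n\to\infty}\|c^n\|^{1/n}=\max_\chi|\chi(c)|,
\end{equation}
where $\chi$ runs over the $\R$-algebra homomorphisms $\mathcal A\to\C$. Note that $\lambda(c^n)=\lambda(c)^n$ and $\lambda(qc)=|q|\lambda(c)$.

We also need to measure the effect of multiplication on higher derivatives.

\begin{defn}
For $c\in k$ and $r\geq2$, let $K_r(c)$ be the infimum of the numbers $K\geq1$ for which there exist $\eta>0$ and $C$ such that
$$
p_r(ca)\leq K\,p_r(a)+C\qquad\text{whenever }p_1(a)\leq\eta .
$$
\end{defn}

The constants $\eta$ and $C$ may depend on $c$ in any way. This freedom gives the uniformity in the next lemma.

\begin{lemma}\label{L:K}
We have $K_r(c)<\infty$ and $K_r(bc)\leq K_r(b)K_r(c)$. Moreover, suppose that $e(ca)$ is given, for all $a$, by one word of length $m$ whose letters are $e(\pm a)$ and fixed diffeomorphisms with Lipschitz constants at most $L$, where $L\geq2$. Then $K_r(c)$ is bounded by a number $K(r,L,m)$ that depends only on $r$, $L$, $m$ and $M$.
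\end{lemma}

\begin{proof}
If $p_1(a)\leq1$, then $\Lip e(\pm a)\leq2$. So the last assertion follows from Lemma \ref{L:est}(iii), the $C^r$ norms of the fixed letters being absorbed in $C$. Finiteness now follows from \eqref{E:mult}. Submultiplicativity holds because $a\to0$ implies $ca\to0$.
\end{proof}

Consequently the limit
$$
\mu_r(c)=\lim_{n\to\infty}K_r(c^n)^{1/n}
$$
exists. It satisfies $1\leq\mu_r(c)\leq K_r(c)$, \ $\mu_r(bc)\leq\mu_r(b)\mu_r(c)$ and $\mu_r(c^n)=\mu_r(c)^n$.

\begin{prop}\label{P:t}
There exists $t\in k^\times$ with $\mu_2(t)\lambda(t)<1$.
\end{prop}

\begin{proof}
Choose an uncountable set $S\subset k\setminus\{0,-1\}$ whose elements have distinct squares. Since $\Diff(M)^2$ is second countable, there are pairwise distinct $x_0,x_1,x_2,\ldots\in S$ such that
$$
h(x_n)\to h(x_0)\quad\text{and}\quad h(x_n+1)\to h(x_0+1).
$$
The diffeomorphism $h(x)h(y)^{-1}$ conjugates $e(a)$ to $e((x/y)^2a)$. By Proposition \ref{P:norm}, we get $\|u^{\pm2}\|\leq1+o(1)$ both for $u=x_n/x_0$ and for $u=(x_n+1)/(x_0+1)$.

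Let $\chi$ be as in \eqref{E:sp}, and put $z_n=\chi(x_n)$. In what follows, $o(1)$ is uniform in $\chi$. We have $\|x_0^{-1}\|^{-1}\leq|z_0|\leq\|x_0\|$, and the bounds just obtained give
$$
|z_n|=|z_0|+o(1),\qquad|z_n+1|=|z_0+1|+o(1).
$$
Since $2\,\mathrm{Re}\,z=|z+1|^2-|z|^2-1$, it follows that $\mathrm{Re}\,z_n=\mathrm{Re}\,z_0+o(1)$ and $|\mathrm{Im}\,z_n|=|\mathrm{Im}\,z_0|+o(1)$. So $z_n$ is within $o(1)$ of $z_0$ or of $\bar z_0$. Therefore two of the three numbers $z_0,z_n,z_{n+1}$ are within $o(1)$ of each other. Put
$$
t_n=\prod_u(u^2-1),\qquad u\in\Big\{\frac{x_n}{x_0},\ \frac{x_{n+1}}{x_0},\ \frac{x_{n+1}}{x_n}\Big\},
$$
a product of three nonzero factors. Each $\chi$ sends one of the factors to a number of size $o(1)$, and the other two to uniformly bounded numbers. Hence $\lambda(t_n)\to0$.

On the other hand, for each of the three values $u=x/y$ we have
$$
e((u^2-1)a)=g\,e(a)\,g^{-1}e(-a),\qquad g=h(x)h(y)^{-1},
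$$
and $g$ tends to the identity as $n\to\infty$. By Lemma \ref{L:K}, $K_2(t_n)\leq K(2,2,4)^3$ for large $n$. So we can take $t=t_n$ with $n$ large.
\end{proof}

\section{Contracting elements and flows}\label{S:C}

We call $c\in k^\times$ {\it contracting} if $p_1(c^n)=O(\theta^n)$ for some $\theta<1$. Positive powers of a contracting element are contracting. We shall prove that $1/m$ is contracting for every integer $m\geq2$, by applying the following two lemmas alternately.

\begin{lemma}\label{L:A}
If $b\in k^\times$ and $\mu_2(b)\lambda(b)<1$, then $b$ is contracting.
\end{lemma}

\begin{proof}
Choose a power $c=b^\ell$ with $K_2(c)\|c\|<1$. Then choose $K>K_2(c)$ and $\theta>\|c\|$ with $K\theta<1$. There are $\eta\in(0,1]$ and $C\geq0$ such that
\begin{equation}\label{E:step}
p_0(ca)\leq\theta\,p_0(a)\quad\text{and}\quad p_2(ca)\leq K\,p_2(a)+C\qquad\text{if }p_1(a)\leq\eta .
\end{equation}
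Let $0<\varepsilon\leq\eta$, and use \eqref{E:small} to pick $a\neq0$ with $p_2(a)\leq\varepsilon$. Suppose that $p_1(c^ja)\leq\eta$ for all $j<n$. Then \eqref{E:step} gives
\begin{equation}\label{E:orbit}
p_0(c^na)\leq\varepsilon\theta^n,\qquad p_2(c^na)\leq C_1K^n,
\end{equation}
where $C_1=1+C/(K-1)$. By \eqref{E:interp},
$$
p_1(c^na)\leq C_2\,(\varepsilon C_1)^{1/2}(K\theta)^{n/2},
$$
with $C_2$ depending only on $M$. If $\varepsilon$ is small enough, the right side is at most $\eta$ for all $n$. By induction, \eqref{E:orbit} then holds for all $n$, and $c^na\to0$.

Now fix $d\in k$. Since $\|d\|$ and $K_2(d)$ are finite, we have $p_0(dc^na)=O(\theta^n)$ and $p_2(dc^na)=O(K^n)$. Interpolating again gives $p_1(dc^na)=O((K\theta)^{n/2})$. Taking $d=b^i/a$ for $0\leq i<\ell$, we see that $b$ is contracting.
\end{proof}

\begin{lemma}\label{L:B}
If $c$ is contracting, then $\mu_r(c)=1$ for every $r\geq2$.
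\end{lemma}

\begin{proof}
Let $\ell$ be so large that $\sum_{i\geq1}p_1(c^{\ell i})\leq1/2$. Put $v=\pm c^\ell$ and $u=1+v$. Then $u\neq0$, because a contracting element is not a root of unity. We claim that $\Lip h(u)^{\pm1}$ is bounded independently of $\ell$.

Put $s_j=\sum_{i=1}^j(-v)^i$. By Lemma \ref{L:est}(iv), $\Lip e(\pm s_j)\leq2$. We have
$$
u^{-1}-1=s_j+u^{-1}(-v)^{j+1},
$$
and the last term tends to $0$ as $j\to\infty$. So $e(\pm s_j)$ converges to $e(\pm(u^{-1}-1))$ in the $C^1$ topology, and $\Lip e(\pm(u^{-1}-1))\leq2$. Also $\Lip e(\pm v)\leq2$. Hence $e(\pm u)$ and $e(\pm u^{-1})$ have Lipschitz constants at most $2\Lip e(\pm1)$, and the claim follows from \eqref{E:h}.

With $u_\pm=1\pm c^\ell$ we have $c^\ell=(u_+^2-u_-^2)/4$. Therefore
$$
e(c^\ell a)=h(\tfrac12)\,h(u_+)\,e(a)\,h(u_+)^{-1}\,h(u_-)\,e(-a)\,h(u_-)^{-1}\,h(\tfrac12)^{-1}.
$$
By Lemma \ref{L:K}, $K_r(c^\ell)\leq K(r,L,8)$ for all large $\ell$, with $L$ independent of $\ell$. Taking $\ell$-th roots gives $\mu_r(c)=1$.
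\end{proof}

\begin{prop}\label{P:m}
For every integer $m\geq2$, the element $1/m$ is contracting.
\end{prop}

\begin{proof}
Let $t$ be as in Proposition \ref{P:t}. It is contracting by Lemma \ref{L:A}, and $\lambda(t)<1$. Replacing $t$ by a power, we may assume that $\mu_2(1/m)\lambda(t)<1$.

We show by induction that $t/m^j$ is contracting for all $j\geq0$. If $t/m^j$ is contracting, then $\mu_2(t/m^j)=1$ by Lemma \ref{L:B}, so $\mu_2(t/m^{j+1})\leq\mu_2(1/m)$. Since $\lambda(t/m^{j+1})\leq\lambda(t)$, Lemma \ref{L:A} shows that $t/m^{j+1}$ is contracting.

It follows that for all $j$,
$$
\mu_2(1/m)^j=\mu_2(1/m^j)\leq\mu_2(t/m^j)\,\mu_2(1/t)=\mu_2(1/t).
$$
Thus $\mu_2(1/m)=1$. Since $\lambda(1/m)=1/m$, Lemma \ref{L:A} applies to $1/m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:flow}]
Fix $a\in k$, $m\geq2$ and $s\geq1$. By Proposition \ref{P:m}, $a/m^n\to0$ and $p_0(a/m^n)=O(\theta^n)$ for some $\theta<1$. Let $\varepsilon>0$. By Lemma \ref{L:B}, there is an $\ell$ with $K_{2s}(1/m^\ell)<(1+\varepsilon)^\ell$. So for all large $n$,
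$$
p_{2s}(a/m^{n+\ell})\leq(1+\varepsilon)^\ell\,p_{2s}(a/m^n)+C,
$$
whence $p_{2s}(a/m^n)=O((1+\varepsilon)^n)$. Choosing $\varepsilon$ with $(1+\varepsilon)\theta<1$ and applying \eqref{E:interp}, we find that $\sum_np_s(a/m^n)<\infty$.

If $q\in\Z[1/m]$ and $|q|<m^{-n_0}$, then $|q|$ is a finite sum of numbers $m^{-n}$ with $n>n_0$, each occurring fewer than $m$ times. By Lemma \ref{L:est}(iv), $p_s(qa)\to0$ as $q\to0$ in $\Z[1/m]$. This holds for every $s$, so the homomorphism $q\mapsto e(qa)$ from $\Z[1/m]$ to the Polish group $\Diff(M)$ is continuous. It therefore extends to a continuous homomorphism $\phi_m\colon\R\to\Diff(M)$. By density, $\phi_m=\phi_{2m}=\phi_2$, so $\phi_2(q)=e(qa)$ for all $q\in\Q$.

A continuous action of a Lie group by $C^\infty$ diffeomorphisms is a $C^\infty$ action (\cite{BM}; \cite{MoZ}, \S 5.2). Thus $\phi_2$ is the flow of a smooth vector field $E(a)$, which is clearly unique.
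\end{proof}

Next we show that $E$ can be differentiated along rational functions. Let $\mathcal O$ be the local ring of $k[T]$ at $T=0$. For $\varphi\in\mathcal O$, the value $\varphi(q)\in k$ is defined for all but finitely many $q\in\Q$.

\begin{cor}\label{C:Taylor}
The map $E\colon k\to\Vect(M)$ is $\Q$-linear. If $\varphi\in\mathcal O$ has Taylor series $\sum\varphi_jT^j$, then for every $n$, in every $C^s$ norm,
$$
E(\varphi(q))=\sum_{j\leq n}q^jE(\varphi_j)+O(q^{n+1})\qquad\text{as }q\to0 .
$$
\end{cor}

\begin{proof}
The flows of $E(a)$ and $E(b)$ commute, and their product agrees with the flow of $E(a+b)$ at rational times. So $E$ is additive. By \eqref{E:conj}, $E(u^2a)=h(u)_*E(a)$. Hence for each $c\in k$ there is a constant $C_{c,s}$ with $\|E(ca)\|_s\leq C_{c,s}\|E(a)\|_s$ for all $a$.

It suffices to show that $E(\psi(q))$ is bounded as $q\to0$, for each $\psi\in\mathcal O$. Write $\psi=\alpha/(1+T\beta)$ with $\alpha,\beta\in k[T]$. Then $\psi(q)=\alpha(q)-q\beta(q)\psi(q)$, so for $|q|\leq1$ we have
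$$
\|E(\psi(q))\|_s\leq C+C|q|\,\|E(\psi(q))\|_s ,
$$
with $C$ independent of $q$. This gives $\|E(\psi(q))\|_s\leq2C$ for small $q$.
\end{proof}

\section{Passage to the Lie algebra}\label{S:L}

We return to a homomorphism $\rho\colon\Gamma\to\Diff(M)$ and prove part (1) of the Main Theorem. We use the following facts, which hold for both choices of $\Gamma$. The nilpotent elements span $\g$. Their exponentials generate $\Gamma$, and $\gamma(\exp N)\gamma^{-1}=\exp(\Ad(\gamma)N)$. On a subalgebra consisting of nilpotent elements, $\exp$ obeys the Campbell--Hausdorff formula.

By the Jacobson--Morozov theorem, every nonzero nilpotent $N\in\g$ belongs to an $\mathfrak{sl}_2$-triple $(N,H,N^-)$, which comes from a $k$-homomorphism $SL_2\to G$. The triple determines opposite parabolic $k$-subgroups whose Lie algebras contain $H$ and whose nilradicals contain $N$ and $N^-$, respectively. Put
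$$
e(a)=\rho(\exp aN),\qquad w=\rho\big(\exp(N)\exp(-N^-)\exp(N)\big).
$$
Then $h(u)$ is the image of an element of $\Gamma$ that multiplies $N$ by $u^2$ in the adjoint representation, so \eqref{E:conj} holds. By Theorem \ref{T:flow}, for every nilpotent $N$ there is a unique vector field $X(N)$ with
$$
\rho(\exp qN)=\exp(qX(N))\qquad(q\in\Q).
$$
Uniqueness gives $X(aN)=E(a)$ and
\begin{equation}\label{E:equiv}
X(\Ad(\gamma)N)=\rho(\gamma)_*X(N)\qquad(\gamma\in\Gamma).
\end{equation}
We have to show that $X$ extends to a homomorphism of Lie rings on $\g$.

\begin{lemma}\label{L:nil}
Let $\uu\subset\g$ be a $k$-subalgebra consisting of nilpotent elements. Then $X\vert_\uu$ is a homomorphism of Lie algebras over $\Q$. For a curve $N(T)\in\uu\otimes_k\mathcal O$ we have, in every $C^s$ norm,
$$
X(N(q))=X(N(0))+qX(N'(0))+O(q^2).
$$
\end{lemma}

\begin{proof}
Any two elements of $\uu$ generate a finite-dimensional nilpotent Lie algebra $\mathfrak v$ over $\Q$. The group $\exp\mathfrak v$ is a dense subgroup of the simply connected Lie group $V$ with Lie algebra $\mathfrak v\otimes\R$. Choose a Malcev basis $Y_1,\dots,Y_l$ of $\mathfrak v$. The formula
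$$
\prod\exp(s_iY_i)\ \mapsto\ \prod\exp(s_iX(Y_i))\qquad(s_i\in\R)
$$
defines a smooth map $V\times M\to M$ that agrees with $\rho$ on $\exp\mathfrak v$. By density it is an action of $V$. Its differential is a homomorphism of Lie algebras, and it agrees with $X$ on $\mathfrak v$ because the corresponding flows agree at rational times. This proves the first assertion. For the second, expand $N(T)$ in a $k$-basis of $\uu$ and apply Corollary \ref{C:Taylor}.
\end{proof}

\begin{lemma}\label{L:bracket}
Let $P,P^-$ be opposite parabolic $k$-subgroups, let $\p$ be the Lie algebra of $P$, and let $\uu,\uu^-$ be the Lie algebras of their unipotent radicals. Let $N_1,\dots,N_l\in\g$ be nilpotent, and write $\sum N_i=Y^-+Y^+$ with $Y^-\in\uu^-$ and $Y^+\in\p$. Then for all $N\in\uu$,
$$
\Big[\sum X(N_i),\,X(N)\Big]=[X(Y^-),X(N)]+X([Y^+,N]).
$$
\end{lemma}

\begin{proof}
Consider $g(T)=\prod\exp(TN_i)\in G(\mathcal O)$. Since $g(0)=1$ and $\mathcal O$ is local, $g(T)$ lies in the big cell. Thus $g(T)=\exp(V(T))\,p(T)$, with $V(T)\in\uu^-\otimes\mathcal O$ and $p(T)\in P(\mathcal O)$. Here $V(0)=0$, $V'(0)=Y^-$, $p(0)=1$ and $p'(0)=Y^+$. The curve $N(T)=\Ad(p(T))N$ lies in $\uu\otimes\mathcal O$, with $N(0)=N$ and $N'(0)=[Y^+,N]$. For small $q$ we have $\Ad(g(q))N=\Ad(\exp V(q))N(q)$, so \eqref{E:equiv} gives
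$$
\Big(\prod\exp(qX(N_i))\Big)_*X(N)=\big(\exp X(V(q))\big)_*X(N(q)).
$$
Now expand both sides to first order in $q$, using Lemma \ref{L:nil} on the right.
\end{proof}

Let $\LL\subset\Vect(M)$ be the Lie algebra over $\Q$ generated by all the $X(N)$, and let $\z$ be its center. Both are invariant under $\rho(\Gamma)$.

\begin{prop}\label{P:bar}
There is a homomorphism of Lie rings $\bar X\colon\g\to\LL/\z$ with $\bar X(N)=X(N)+\z$ for all nilpotent $N$.
\end{prop}

\begin{proof}
If $\sum N_i=0$, then Lemma \ref{L:bracket} shows that $\sum X(N_i)$ commutes with every $X(N)$, so it lies in $\z$. Hence $X$ induces an additive map $\bar X\colon\g\to\LL/\z$, which is $\Gamma$-equivariant by \eqref{E:equiv}.

Let $N$ be nilpotent and $Y\in\g$. Choose representatives $Z_j\in\LL$ of $\bar X((\ad N)^jY)$, with $Z_j=0$ for large $j$. By equivariance, for every $q\in\Q$ the vector field
$$
(\exp qX(N))_*Z_0-\sum_j\frac{q^j}{j!}Z_j
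$$
lies in $\z$. Its derivative at $q=0$, which is $[X(N),Z_0]-Z_1$, therefore commutes with $\LL$. It also belongs to $\LL$, so it lies in $\z$. Thus $[\bar X(N),\bar X(Y)]=\bar X([N,Y])$, and this suffices because the nilpotent elements span $\g$.
\end{proof}

It remains to lift $\bar X$ to $\LL$. We first do so on subalgebras of type $\mathfrak{sl}_2$.

\begin{lemma}\label{L:sl2}
Let $\s$ be the $k$-span of an $\mathfrak{sl}_2$-triple $(N,H,N^-)$. Then $\bar X\vert_\s$ lifts to a homomorphism of Lie rings $\s\to\LL$ that sends $N$ to $X(N)$.
\end{lemma}

\begin{proof}
Put $E(a)=X(aN)$, $E^-(b)=X(bN^-)$ and $D(c)=[E(c),E^-(1)]$. These maps are additive, and $D(c)$ represents $\bar X(cH)$. We claim that
\begin{equation}\label{E:ab}
[E(a),E^-(b)]=D(ab).
\end{equation}
For small $q$, put $u=1+q^2ab$ and consider the element
$$
g_{a,b}(q)=\exp\Big(-\frac{qb}{u}N^-\Big)\exp(qaN)\exp(qbN^-)\exp\Big(-\frac{qa}{u}N\Big)
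$$
of $\Gamma$. A computation in $SL_2$ shows that its image in $G(k)$ is the image of $\mathrm{diag}(u,u^{-1})$. Hence $g_{a,b}(q)=g_{ab,1}(q)$ for small $q$. (When $\Gamma$ is the universal cover of $G(\R)$, this holds because both elements tend to the identity as $q\to0$.) By Corollary \ref{C:Taylor}, $E(qa/u)=qE(a)+O(q^3)$ and $E^-(qb/u)=qE^-(b)+O(q^3)$. Therefore, as maps $M\to\R^D$,
$$
\rho(g_{a,b}(q))=\id+q^2[E(a),E^-(b)]+O(q^3),
$$
and \eqref{E:ab} follows.

Next, write $cH=\sum N_i$ with $N_i$ nilpotent, so that $D(c)\equiv\sum X(N_i)$ modulo $\z$. Apply Lemma \ref{L:bracket} to the two parabolic subgroups attached to the triple, in both orders. In each case $Y^-=0$, and we obtain
$$
[D(c),E(a)]=2E(ca),\qquad[D(c),E^-(b)]=-2E^-(cb).
$$
Together with \eqref{E:ab} and the Jacobi identity, this gives
$$
[D(c),D(c')]=2[E(cc'),E^-(1)]-2[E(c'),E^-(c)]=0 .
$$
The $E(a)$ commute with one another, as do the $E^-(b)$. So $aN+cH+bN^-\mapsto E(a)+D(c)+E^-(b)$ is the required homomorphism.
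\end{proof}

For split $\g$, the next lemma also follows from Kassel's description \cite{Ka} of the universal central extension. We give a direct proof that covers all forms.

\begin{lemma}\label{L:central}
Let $\s\subset\g$ be a $k$-subalgebra isomorphic to $\mathfrak{sl}_2(k)$. A central extension of $\g$, as a Lie algebra over $\Q$, splits if it splits over $\s$.
\end{lemma}

\begin{proof}
Let $\omega\colon\g\times\g\to Z$ be a $\Q$-bilinear cocycle defining the extension. For $a\in k$ put
$$
\kappa_a(x,y)=\omega(ax,y)-\omega(x,ay).
$$
This form is symmetric. Subtracting the cocycle identities for the triples $(ax,z,y)$ and $(x,z,ay)$ gives $\kappa_a([x,z],y)=\kappa_a(x,[z,y])$. For $b\in k$ it follows that
$$
\kappa_a(b[x,z],y)=\kappa_a(x,[bz,y])=\kappa_a(x,[z,by])=\kappa_a([x,z],by).
$$
As $\g$ is perfect, $\kappa_a$ factors through $\g\otimes_k\g$, and hence through the $\g$-coinvariants of this space. Since $\g$ is absolutely simple, the Killing form $\langle\cdot,\cdot\rangle$ identifies these coinvariants with $k$. So $\kappa_a(x,y)=\psi_a(\langle x,y\rangle)$ for some additive map $\psi_a\colon k\to Z$.

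On $\s$, the value $\omega(x,y)$ depends only on $[x,y]$, so $\kappa_a$ vanishes on $\s\times\s$. The Killing form of $\g$ maps $\s\times\s$ onto $k$, and therefore $\psi_a=0$. This holds for all $a$, so $\omega$ factors through $\Lambda^2_k\g$. Being a cocycle, it vanishes on the image of the boundary map $\Lambda^3_k\g\to\Lambda^2_k\g$. By Whitehead's second lemma, that image is the kernel of the bracket $\Lambda^2_k\g\to\g$. Thus $\omega$ is a coboundary.
\end{proof}

\begin{thm}\label{T:Lie}
There is a unique homomorphism of Lie rings $d\rho\colon\g\to\Vect(M)$ such that $\rho(\exp N)=\exp(d\rho(N))$ for all nilpotent $N$. It satisfies
$$
d\rho(\Ad(\gamma)Y)=\rho(\gamma)_*d\rho(Y)\qquad(\gamma\in\Gamma,\ Y\in\g).
$$
\end{thm}

\begin{proof}
Pull back the central extension $\LL\to\LL/\z$ along $\bar X$. By Lemmas \ref{L:sl2} and \ref{L:central}, the resulting extension of $\g$ splits, so $\bar X$ lifts to a homomorphism $d\rho\colon\g\to\LL$. Two lifts of $\bar X\vert_\s$ agree on brackets, and hence on all of $\s$. Applying Lemma \ref{L:sl2} to a triple containing $N$, we get $d\rho(N)=X(N)$.

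Any homomorphism as in the statement is $\Q$-linear, so it agrees with $X$ on nilpotent elements. Since these span $\g$, uniqueness follows, and equivariance follows from \eqref{E:equiv}.
\end{proof}

\section{Finite-dimensionality along orbits}\label{S:F}

In this section we complete the proof of the Main Theorem. Put $A=k\otimes_\Q\R$. We extend $d\rho$ to a homomorphism of real Lie algebras defined on
$$
\g_A=\g\otimes_\Q\R=\g\otimes_kA .
$$
For an ideal $I$ of $A$ and the quotient $B=A/I$, we write $\g_I=\g\otimes_kI$ and $\g_B=\g\otimes_kB$.

\begin{lemma}\label{L:ideal}
Let $m=\dim G$. Every real subalgebra $\h\subset\g_A$ of finite codimension $d$ contains $\g_I$ for some ideal $I\subset A$ with $\dim_\R A/I\leq(m+m^2)d+m^2d^2$.
\end{lemma}

\begin{proof}
Let $y_1,\dots,y_m$ be a $k$-basis of $\g$. Since $\g$ is perfect, we can write $y_i=\sum_j[z_{ij},y_j]$ with $z_{ij}\in\g$. Consider the real subspaces
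\begin{align*}
V&=\{b\in A\mid y_i\otimes b\in\h\text{ for all }i\},\\
V'&=\{b\in V\mid z_{ij}\otimes b\in\h\text{ for all }i,j\}.
\end{align*}
Their codimensions in $A$ are at most $md$ and $(m+m^2)d$. The identity $y_i\otimes b'b=\sum_j[z_{ij}\otimes b',y_j\otimes b]$ shows that $V'V\subset V$. So multiplication defines a linear map $V'\to\mathrm{End}_\R(A/V)$. Its kernel $J$ has codimension at most $m^2d^2$ in $V'$. The ideal $I=JA$ contains $J$ and is contained in $V$. Hence $\g_I=\sum_iy_i\otimes I\subset\h$.
\end{proof}

Let $\mathcal G\subset\Diff(M)$ be the group generated by the flows of the vector fields $d\rho(N)$ with $N\in\g$ nilpotent. It contains $\rho(\Gamma)$. For $s\in\R$ and $Y\in\g_A$ we have
\begin{equation}\label{E:real}
\big(\exp s\,d\rho(N)\big)_*d\rho(Y)=d\rho\big(\exp(s\ad N)Y\big).
\end{equation}
Indeed, this holds for rational $s$ by Theorem \ref{T:Lie}, and both sides are continuous in $s$.

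For $x\in M$, let $\h_x$ be the set of $Y\in\g_A$ such that $d\rho(Y)$ vanishes at $x$. It is a subalgebra of codimension at most $\dim M$. Let $I_x$ be the largest ideal $I\subset A$ with $\g_I\subset\h_x$. By Lemma \ref{L:ideal}, $A/I_x$ is finite-dimensional, of dimension bounded in terms of $\dim G$ and $\dim M$. By \eqref{E:real}, each space $d\rho(\g_I)$ is $\mathcal G$-invariant, so $I_x$ depends only on the $\mathcal G$-orbit of $x$.

\begin{proof}[Proof of the Main Theorem]
The assertion on the characteristic is Corollary \ref{C:charp}, and part (1) is Theorem \ref{T:Lie}.

(2) By the orbit theorem \cite{Su}, the orbits of $\mathcal G$ are connected immersed submanifolds, and the generating flows restrict to smooth flows on them. Let $O$ be the orbit of $x$, put $B=A/I_x$, and let $f\colon k\to B$ be the natural map. Then $f(k)$ spans $B$, and $d\rho$ induces a homomorphism $\g_B\to\Vect(O)$ whose image is spanned by complete vector fields.

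By Palais's theorem (\cite{Pa}, Chapter IV), a finite-dimensional Lie algebra generated by complete vector fields integrates to a Lie group action. So we obtain a smooth action $\sigma$ on $O$ of the simply connected Lie group $\widetilde G$ with Lie algebra $\g_B$. This action contains the flows that generate $\mathcal G$, so it is transitive, and
\begin{equation}\label{E:gen}
\sigma(\exp(N\otimes1))=\rho(\exp N)\vert_O\qquad\text{for all nilpotent }N\in\g .
\end{equation}

The quotient $\bar B$ of $B$ by its radical is a product of copies of $\R$ and $\C$. The map $G(B)\to G(\bar B)$ is surjective with contractible kernel. Since $G$ is simply connected, the factors of $G(\bar B)$ are connected (\cite{PR}, \S 7.2), and the complex factors are simply connected. Thus $\widetilde G$ is the universal cover of $G(B)$. The kernel $\pi$ of $\widetilde G\to G(B)$ is the product of the fundamental groups of the real factors of $G(\bar B)$.

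Let $\Delta\subset\widetilde G$ be the set of all products $\prod\exp(N_i\otimes1)$, with $N_i$ nilpotent, for which $\prod\exp N_i=1$ in $\Gamma$. It is a subgroup of $\pi$, and it acts trivially on $O$ by \eqref{E:gen}. So $\sigma$ descends to the covering group $\widehat G=\widetilde G/\Delta$ of $G(B)$. By the definition of $\Delta$, the assignment $\exp N\mapsto\exp(N\otimes1)$ defines a homomorphism $\widehat F\colon\Gamma\to\widehat G$ lifting $F$. By \eqref{E:gen}, $\rho\vert_O=\sigma\circ\widehat F$.

(3) If the $\Gamma$-orbit of $x$ is dense, then so is $O$, and the vector fields in $d\rho(\g_{I_x})$ vanish on all of $M$. The argument just given then applies with $M$ in place of $O$.

It remains to show that $\Delta=\pi$ when $\Gamma$ is $G(\R)$ or $G(\C)$. If $\bar B$ has no real factor, which is always so for $k=\C$, then $\pi$ is trivial. Suppose that $k=\R$ and that $\bar B$ has a real factor. There is only one, because $f(\R)$ spans $B$ and the only ring endomorphism of $\R$ is the identity. Projection to this factor identifies $\pi$ with the kernel of the universal covering of $G(\R)$. Each element $z$ of that kernel is a product $\prod\exp N_i$ in the universal cover, with $N_i$ nilpotent. Then $\prod\exp(N_i\otimes1)$ belongs to $\Delta$ and projects to $z$. So $\Delta=\pi$.
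\end{proof}

\section{Automatic continuity}\label{S:A}

We now show that an orbit on which $B$ is larger than $\R$ cannot have small dimension.

\begin{lemma}\label{L:codim}
Let $\mathfrak a$ be a complex simple Lie algebra with dual Coxeter number $h^\vee$, let $\p$ be a subalgebra, and let $W\neq\mathfrak a$ be a $\p$-invariant subspace. Then
$$
\codim\p+\codim W\geq2h^\vee-2 .
$$
In particular, $\dim\mathfrak a\geq2h^\vee-2$, and every proper subalgebra has codimension at least $h^\vee-1$.
\end{lemma}

\begin{proof}
The adjoint group has a unique closed orbit in $\mathbb P(\mathfrak a)$. It is the projectivization of the minimal nilpotent orbit, which has dimension $2h^\vee-2$ by \cite{Wa}. This closed orbit lies in the closure of every orbit, and adjoint orbits have even dimension. So $\dim[\mathfrak a,y]\geq2h^\vee-2$ for all $y\neq0$.

Take $y\neq0$ in the orthogonal complement $W^\perp$ for the Killing form. Then $[\p,y]\subset W^\perp$, and hence $\dim[\mathfrak a,y]\leq\codim\p+\codim W$. For the last assertions, take $(\p,W)=(\mathfrak a,0)$ and $W=\p$, respectively.
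\end{proof}

\begin{prop}\label{P:dim}
Let $O$ be the $\mathcal G$-orbit of $x$, and let $B=A/I_x$. If $\dim_\R B\geq2$, then $\dim O\geq2h^\vee-2$.
\end{prop}

\begin{proof}
Put $B_\C=B\otimes_\R\C$, and let $\h\subset\g\otimes_kB_\C$ be the complexified stabilizer of $x$. Its complex codimension is $\dim O$. It contains no subalgebra $\g\otimes_kI$ with $I$ a nonzero ideal of $B_\C$. For otherwise it would contain $\g\otimes_k(I+\bar I)$, contrary to the maximality of $I_x$. Each $\C$-algebra homomorphism $\chi\colon B_\C\to\C$ induces a surjection of $\g\otimes_kB_\C$ onto a complex simple Lie algebra $\g_\chi$ of the same type as $G$. Let $\p_\chi$ be the image of $\h$ in $\g_\chi$.

Suppose first that $B_\C$ has nonzero radical, and let $I$ be a minimal nonzero ideal contained in it. Then $I$ is one-dimensional, and $B_\C$ acts on it through some $\chi$. The ideal $\mathfrak n=\g\otimes_kI$ maps to zero in $\g_\chi$, and as a module it is the adjoint representation of $\g_\chi$. The subspace $W=\h\cap\mathfrak n$ is proper and $\p_\chi$-invariant. By Lemma \ref{L:codim},
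$$
\codim\h\geq\codim\p_\chi+\dim\mathfrak n/W\geq2h^\vee-2 .
$$

Otherwise $\g\otimes_kB_\C$ is the direct product of the $\g_\chi$, and there are at least two factors. If $\p_\chi=\g_\chi$ for some $\chi$, then $\h\cap\g_\chi$ is a proper ideal of $\g_\chi$, hence zero, and $\codim\h\geq\dim\g_\chi\geq2h^\vee-2$. If all the $\p_\chi$ are proper, then $\codim\h\geq\sum_\chi\codim\p_\chi\geq2(h^\vee-1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:cont}]
Let $k=\R$, and pull the action back to the universal cover $\Gamma$ of $L$. If $\dim M<2h^\vee-2$, then Proposition \ref{P:dim} shows that on every orbit either $B=0$, or $B=\R$ and $f=\id$. So for $a\in\R$ and $Y\in\g$, the vector field $d\rho(aY)-a\,d\rho(Y)$ vanishes on every orbit. Thus $d\rho$ is $\R$-linear, and it integrates to a smooth action of $\Gamma$ on $M$. This action agrees with $\rho$ on the generators $\exp N$, so it equals $\rho$ and descends to $L$. The second assertion is proved in Example \ref{E:sharp} below.
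\end{proof}

\begin{proof}[Proof of Corollary \ref{C:fields}]
A nontrivial action has an orbit with $B\neq0$, and any homomorphism $B\to\C$ embeds $k$ in $\C$. Conversely, an embedding $k\to\C$ gives a nontrivial action on a complex flag variety. If $k$ does not embed in $\R$, then $\dim B\geq2$ whenever $B\neq0$, and Proposition \ref{P:dim} applies. Finally, $\Q_p$ embeds in $\C$ but not in $\R$, and $SL_n(\C)$ acts on the product of $\C P^{n-1}$ with any torus.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:Q}]
One implication is trivial. For the other, let $\rho$ be an extension to $SL_n(k)$. The restriction of $d\rho$ to $\mathfrak{sl}_n(\Q)$ extends $\R$-linearly to $\mathfrak{sl}_n(\R)$, and then integrates to a smooth action of the universal cover of $SL_n(\R)$. The kernel of the covering is generated by the fourth power of $\exp(E_{12})\exp(-E_{21})\exp(E_{12})$, where the $E_{ij}$ are the matrix units. This fourth power acts trivially, because the corresponding word equals $1$ in $SL_n(\Q)$. So we obtain a smooth action of $SL_n(\R)$. It agrees with $\rho$ on rational elementary matrices, and hence on $SL_n(\Q)$.
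\end{proof}

\begin{example}\label{E:sharp}
Let $G$ be split over $\R$, with its standard $\Q$-structure. Let $Q\subset\mathbb P(\g)$ be the set of real points of the projectivized minimal nilpotent orbit. It is a closed manifold of dimension $2h^\vee-3$, and the lines in $Q$ span $\g$. The circle bundle
$$
M_0=\{(\ell,[v:s])\in Q\times\mathbb P(\g\oplus\R)\mid v\in\ell\}
$$
is a closed manifold of dimension $2h^\vee-2$. Let $B=\R[\varepsilon]$ with $\varepsilon^2=0$. The Lie group $G(B)=\g\rtimes G(\R)$ acts smoothly on $M_0$ by
$$
(Y,g)\cdot(\ell,[v:s])=\big(\Ad(g)\ell,\ [\Ad(g)v:s+\langle Y,\Ad(g)v\rangle]\big).
$$
Choose a nonzero derivation $\partial$ of the field $\R$, and put $f(a)=a+\partial(a)\varepsilon$. We obtain an action $\rho$ of $G(\R)$ on $M_0$ that is trivial on the center. It therefore gives an action of every connected Lie group with Lie algebra $\g$. If $N$ is a rational root vector, then $F(\exp aN)=(\partial(a)N,\exp aN)$. So $\rho(\exp aN)$ agrees with the continuous action of $(0,\exp aN)$ for all rational $a$, but not for all real $a$. Hence $\rho$ is discontinuous.
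\end{example}

\begin{example}\label{E:family}
Keep the notation of Example \ref{E:sharp}, and let $x_1,x_2,\ldots\in\R$ be algebraically independent over $\Q$. There is a derivation $\partial\colon\R\to C^\infty(S^1)$ that sends $x_j$ to the function $\cos j\vartheta$. Evaluating at $\vartheta\in S^1$ gives a derivation of $\R$, and hence an action of $G(\R)$ on $M_0\times\{\vartheta\}$. Together these form an action by diffeomorphisms of $M_0\times S^1$. The vector fields $d\rho(x_jN)-x_j\,d\rho(N)$ are the products of one nonzero vector field on $M_0$ with the functions $\cos j\vartheta$, so they are linearly independent over $\R$. Thus $\rho$ is not standard on the whole manifold, and the hypothesis in part (3) of the Main Theorem cannot be omitted.
\end{example}

\begin{remark}
In characteristic zero, the uncountability of $k$ was used only to obtain \eqref{E:small} and the sequence $x_n$ in Proposition \ref{P:t}. We have no substitute for these two steps over countable fields. The argument also depends on unipotent elements, so it does not apply to anisotropic groups such as $SO(3)$.
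\end{remark}

\end{document}
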